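\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}
\newtheorem*{prob*}{\bf Problem}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathsf f}

\begin{document}

\title[The first nonvanishing quadratic twist]{A power saving for the first nonvanishing quadratic twist at every level}
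\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of fixed even weight, arbitrary level $N$ and trivial nebentypus. We prove unconditionally that $L(1/2,\pi_f\otimes\chi_d)\neq0$ for a fundamental discriminant $d$ with $|d|\ll N^{1-\delta}$, where $\delta>0$. This breaks the convexity bound of Hoffstein and Kontorovich at all levels, including primes. We also obtain $|d|\ll(NN_0)^{1/2+\eps}$, where $N_0$ is the squarefree part of $N$. Dunn had proved this for twist-minimal forms of odd cubefree level under the Lindel\"of hypothesis. In particular, every elliptic curve over $\Q$ of conductor $N$ has a twist of rank zero with $|d|\ll N^{1-\delta}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
The following question goes back to Hoffstein and Kontorovich \cite{HK}.

\begin{prob*}
Given a cuspidal automorphic representation $\pi$ of $\GL_2(\A_\Q)$, how far must one search among the fundamental discriminants $d$ to find one with
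\begin{equation}\label{nv}
L(1/2,\pi\otimes\chi_d)\neq0\,?
\end{equation}
\end{prob*}

We study the level aspect. Throughout, $f$ is a normalised holomorphic newform of even weight $k$, level $N$ and trivial nebentypus, and $\pi=\pi_f$. We write $N=N_0N_1^2$ with $N_0$ squarefree, and we count $1$ as a fundamental discriminant.

Hoffstein and Kontorovich obtain \eqref{nv} with $|d|\ll N^{1+\eps}$. They interpret this as the convexity bound for a double Dirichlet series, and conjecture that $|d|\ll N^\eps$ is possible. Dunn \cite{Du} treats twist-minimal $f$ of odd cubefree level. Assuming subconvex bounds with exponents $1/4-\delta_1$ for the quadratic twists and $1/4-\delta_2$ for the symmetric square, he finds a positive $d$ coprime to $2N$ with
\begin{equation}\label{dunn}
d\ll N^\eps\big(N^{9/4-7\delta_1}N_0^{7/4-5\delta_1}+N^{1-6\delta_2}N_0^{-2\delta_2}\big).
\end{equation}
This saves a power only if $\delta_1>5/28$, and for squarefree $N$ it saves nothing even under the Lindel\"of hypothesis. For the analogous problem for derivatives, Petrow \cite{Pe} saves powers of $\log N$ under GRH.

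If $(d,N)=1$, the root number of $\pi\otimes\chi_d$ is $\eps(\pi)\chi_d(-N)$. Accordingly we call a sign $\eta\in\{\pm1\}$ \emph{permissible} unless $N$ is a square and $\eta=-\eps(\pi)$. At least one sign is always permissible.

\begin{theorem}\label{main}
For every even $k\ge2$ there is $\delta=\delta(k)>0$ with the following property. Let $f$ be a newform of weight $k$, any level $N$ and trivial nebentypus, and let $\eta$ be permissible. Then \eqref{nv} holds for an odd fundamental discriminant $d$ with
\[
0<\eta d\ll_k N^{1-\delta}.
\]
\end{theorem}

\begin{theorem}\label{second}
For the same $f$ and $\eta$, \eqref{nv} holds for a fundamental discriminant $d$ with $(d,2N)=1$ and
\[
0<\eta d\ll_k 81^{\omega(N)}(NN_0)^{1/2}\log 2N\ll_{k,\eps}(NN_0)^{1/2+\eps}.
\]
\end{theorem}

\begin{remark*}
~\begin{itemize}
\item Both theorems are unconditional. Theorem \ref{second} contains the limiting case $\delta_1=1/4$ of \eqref{dunn}, without the restrictions on $N$ and $f$.
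\item Theorem \ref{main} rests on a subconvex bound for the double Dirichlet series in the level aspect (Proposition \ref{Zprop}). For squarefree $N$ this evaluates a weighted first moment over a range shorter than $N$ by a power; see \eqref{moment}.
\item We do not prove the conjectured bound $N^\eps$. Our $\delta$ is small and we have not computed it. For composite $N$, the discriminant in Theorem \ref{main} may share a factor with $N$.
\end{itemize}
\end{remark*}

Modularity \cite{BCDT} and Kolyvagin's theorem \cite{Kol} now give

\begin{corollary}
There is an absolute constant $\delta>0$ such that every elliptic curve $E/\Q$ of conductor $N$ has a quadratic twist $E^{(d)}$ of Mordell--Weil rank zero with
\[
|d|\ll_\eps\min\big(N^{1-\delta},(NN_0)^{1/2+\eps}\big).
\]
\end{corollary}

\subsection{Heuristics and outline}
Suppose first that $N$ is prime, and put $\ff(z)=y^{k/2}f(z)$. As in Friedberg and Hoffstein \cite{FH},
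\[
Z(w)\approx\sum_d\frac{L(1/2,\pi\otimes\chi_d)}{|d|^{w}}\approx\int_{\Gamma_0(4N)\backslash\mathbb H}\ff\,E\,\overline G\,\frac{dx\,dy}{y^2},
\]
where $E$ and $G$ are Eisenstein series of half-integral weight and of levels $4$ and $4N$. On $\Re w=1/2$, Cauchy's inequality suggests $Z(w)\ll N^{1/2+\eps}$. This corresponds to $|d|\ll N^{1+\eps}$.

To do better we use amplification \cite{DFI}, in the form for periods due to Venkatesh \cite{Ve} and Michel and Venkatesh \cite{MV}. We amplify $G$ rather than $f$. This succeeds provided that $|\ff|^2$ and its Hecke variants equidistribute with a power saving. A logarithmic saving is due to Nelson \cite{N1}.

Nelson \cite{N2} also showed, for prime level, that the power saving follows from subconvexity for $L(s,\Ad\pi\otimes\chi)$. In Section \ref{mass} we prove the version of this reduction that we need for composite levels. We use his observation that a product of two theta functions has no cuspidal part \cite{N4}, and the quadratic Hecke sums suggested in \cite{N3}.

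Subconvexity for the adjoint lift was announced for prime level by Munshi \cite{Mu}, and Mitra \cite{Mit} has treated certain forms of level $p^2$. We use neither result, and prove the required bound in Section \ref{adj}. There we amplify a $\GL_3\times\GL_3$ Rankin--Selberg period $\int\phi FE$ with $\phi\in\Ad\pi\otimes\chi$ and with $F$ and $E$ Eisenstein. The off-diagonal terms are of size $N^{-1/2}\|F\|_4^2$, so we need $\|F\|_4\ll N^{1/4-\delta}$. Somewhat as in Burgess's method, we write $F$ as a long Hecke average of a short sum, and show that the terms of the short sum are nearly independent.

Theorem \ref{second} has a separate proof. The Shimura correspondent of $\pi$ contains a vector-valued form whose Fourier frequencies have denominator $O((NN_0)^{1/2})$. Such a form cannot vanish to much higher order than this denominator.

Section \ref{prelim} collects preliminaries. Section \ref{mds} bounds $Z(w)$, Section \ref{theta} proves Theorem \ref{second}, and Section \ref{end} proves Theorem \ref{main}.

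\section*{Conventions}
Implied constants may depend on $k$ and $\eps$. The letters $A$ and $\delta$ denote large and small positive constants, independent of $f$ and $\eps$. All of $A,\delta,\eps$ may change from line to line.

In Sections \ref{prelim}--\ref{mds} we fix a factorisation
\[
N=qN',\qquad q>1\text{ odd and squarefree},\qquad(q,N')=1,
\]
and a parameter $P\ge2N'$ bounding the auxiliary data. The notations $X\preceq Y$ and $X=O^*(Y)$ mean $|X|\ll P^Aq^\eps Y$. The savings claimed below are trivial if $P$ exceeds a fixed power of $q$. In proofs we therefore assume that $q$ is large and that $P$ is at most a small power of $q$.

Automorphic quotients carry their probability measures, and classical forms are identified with their adelic lifts. We put $\hgt(z)=\max_{\gamma\in\SL_2(\Z)}\Im\gamma z$. A sum over $\ell\sim L$ runs over the primes in $[L,2L]$ at which all data are unramified. We fix a nonzero smooth function $V\ge0$ supported on $[1,2]$, and denote Mellin transforms by a tilde.

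\section{Preliminaries}\label{prelim}

\subsection{$L$-functions}
Write $f(z)=\sum a(n)e(nz)$ with $a(n)=\lambda(n)n^{(k-1)/2}$. By Deligne's theorem $\pi$ is tempered. At $p\mid q$ it is an unramified twist of the Steinberg representation, so it has no self-twist. Let $\chi$ be a Dirichlet character of conductor at most $P$ and prime to $q$. By \cite{GJ},
\[
\Pi:=\Ad\pi\otimes\chi
\]
is cuspidal on $\GL_3$. It is tempered, and is an unramified twist of Steinberg at each $p\mid q$. Its conductor is $q^2N''$ with $N''\le P^A$, and for given $k$ there are at most two possibilities for $\Pi_\infty$. The convexity bound reads
\begin{equation}\label{conv}
\mathcal L(z):=q^{z-1}L(z,\Pi)\preceq(1+|z|)^A,\qquad0\le\Re z\le1.
\end{equation}

\subsection{Rankin--Selberg integrals}
Let $n\in\{2,3\}$. Let $U_n\subset\GL_n$ be the upper unipotent group, $w_0$ the antidiagonal permutation matrix, and $e_n=(0,\dots,0,1)$. The local integrals of \cite{JPSS} are
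\[
\Psi_v(s,W,W',\Phi)=\int_{U_n\backslash\GL_n(\Q_v)}W(g)W'(g)\Phi(e_ng)|\det g|^s\,dg,
\]
where $\GL_n(\Z_p)$ and $U_n(\Z_p)$ have volume one. The integral of a cusp form against a second form and the mirabolic Eisenstein series $E(g,\Phi,s)$ unfolds to their product. For a unitary generic representation, the norm $\|W\|^2=\int_{U_{n-1}\backslash\GL_{n-1}}|W(\diag(h,1))|^2dh$ is $\GL_n$-invariant, and is preserved by passing to $W(w_0{}^tg^{-1})$.

\begin{lemma}\label{local}
Let $\sigma$ be an unramified twist of the Steinberg representation of $\GL_n(\Q_p)$. Let $\sigma'$ be another such twist or an unramified principal series. Let $W,W'$ be Iwahori-fixed Whittaker functions for $\sigma,\sigma'$, relative to opposite unramified characters. Put $a_0=\diag(p^{1-n},\dots,p^{-1},1)$ and $g_0=a_0w_0$. Then, with a constant $\beta_p\asymp1$,
\[
\Psi_p(s,W,W',\one_{\Z_p^n})=\beta_pW(g_0)W'(g_0)L(s,\sigma\times\sigma')\cdot
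\begin{cases}p^{s-1},&n=2,\\ p^{3s-4},&n=3.\end{cases}
\]
\end{lemma}

\begin{proof}
Put $\nu=n(n-1)/2$ and use Iwasawa coordinates $g=ua\kappa$. The integrand vanishes unless $|a_i/a_{i+1}|\le p$ and $|a_n|\le1$. Hence $\Psi_p$ is $p^{\nu s}$ times a power series in $p^{-s}$, whose first term comes from $a=a_0$. The function $\kappa\mapsto W(a_0\kappa)$ transforms on the left by a generic character of $U_n(\mathbb F_p)$. It is therefore supported on the open Bruhat cell, on which $WW'(a_0\kappa)$ is constant. Let $\beta_p$ be the measure of this cell.

It follows that the Laurent polynomial $\Psi_p/L$ in $p^s$ has degree at most $\nu$, with the stated term of degree $\nu$. The same support argument applies to the dual integral. Since $\sigma\times\sigma'$ has conductor $p^{2\nu}$, the local functional equation excludes terms of degree less than $\nu$.
\end{proof}

For unitary $\sigma$ we have $\Psi_p(1,W,\overline W,\one_{\Z_p^n})\asymp\|W\|^2$. So Lemma \ref{local} gives
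\begin{equation}\label{Wg}
|W(g_0)|\asymp p^{(n-2)/2}\|W\|.
\end{equation}

A cusp form in $\pi$, $\Pi$ or $\widetilde\Pi$ with Whittaker function $\prod W_v$ will be called \emph{tame} if, for some $R\le P^A$ prime to $q$:
\begin{itemize}
\item $W_p$ is spherical with $W_p(1)=1$ for $p\nmid qR$;
\item $W_p$ is Iwahori-fixed with $\|W_p\|\asymp1$ for $p\mid q$;
\item $\prod_{v\mid R\infty}W_v$ is fixed by the principal congruence subgroup of level $R$, and its derivatives of each fixed order have norm $\preceq1$.
\end{itemize}
For example, $\ff$ is tame. Let $\lambda_1(g)$ be the length of a shortest vector in the unimodular lattice attached to $g$. For $n=2$ we have $\lambda_1^{-2}=\hgt$.

\begin{lemma}\label{cusp}
If $\phi$ is tame, then $\int|\phi|^2\lambda_1^{-n(1+\eps)}\preceq1$.
\end{lemma}

\begin{proof}
Majorise $\lambda_1^{-n(1+\eps)}$ by the spherical series $E(g,\Phi,1+\eps)$ and unfold. The unramified places contribute at most $\zeta(1+\eps)^{n^2}$, and Lemma \ref{local} handles $p\mid q$. At the primes dividing $R$ the integrand is supported on $|\det g|\le R^3$, so we may compare with $s=1$. The archimedean integral is bounded by a fixed Sobolev norm.
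\end{proof}

\subsection{Metaplectic Hecke operators}
We consider genuine automorphic functions $T$ on the double cover of $\SL_2(\A)$, and use the splitting over $\SL_2(\Z_p)$ for odd $p$. Put $n(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ and $t(a)=\diag(a,a^{-1})$.

On Iwahori-fixed vectors at an odd prime $p$, let $\mathsf U_p$ be the average of the right translations by $n(b)t(p)$, $b\bmod p^2$. Let $\mathsf P_p$ be the projection onto $\SL_2(\Z_p)$-fixed vectors. Then
\begin{equation}\label{U}
\mathsf U_p=p^{-3/2}\big((p+1)\mathsf P_p-1\big)\mathsf M_p,\qquad\mathsf M_p\text{ unitary}.
\end{equation}
Indeed, $p^2\mathsf U_p$ is the product of the two generators of the Iwahori--Hecke algebra. One generator is $(p+1)\mathsf P_p-1$. The other is the intertwining operator of the representation of $\SL_2(\mathbb F_p)$ induced from the Legendre symbol, and is $p^{1/2}$ times a unitary operator; see \cite{GS,Koh}.

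Suppose that $m$ is odd and $T$ is spherical at its prime factors. Let $T^m$ be the translate of $T$ by $t(m)$ at these primes. Since $\|\mathsf U_p\|\le p^{-1/2}$,
\begin{equation}\label{decay}
|\langle T^m,T\rangle|\le m^{-1/2}\|T\|^2.
\end{equation}
Let $\mathcal T_m$ be $m^{-1}$ times the operator of the double coset of $t(m)$, normalised to be self-adjoint. These operators commute and are multiplicative in $m$. They satisfy
\begin{equation}\label{hecke}
|\langle\mathcal T_mT,T\rangle|\le2^{\omega(m)}m|\langle T^m,T\rangle|,\qquad\mathcal T_{\ell^2}=\mathcal T_\ell^2-1-\ell^{-1},
\end{equation}
and $\mathcal T_{\ell^2}^2$ is a combination of $1,\mathcal T_{\ell^2},\mathcal T_{\ell^4}$ with bounded coefficients. Here $\mathcal T_\ell$ is Shimura's $T(\ell^2)$ in the unitary normalisation \cite{Sh}.

\section{The adjoint $L$-function}\label{adj}

\begin{prop}\label{adprop}
For real $\tau$ with $|\tau|\le P$ we have $L(1/2+i\tau,\Pi)\preceq q^{1/2-\delta}$.
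\end{prop}

\subsection{A short sum on pairs of lattices}
Let $\mathcal X=\R_+\GL_3(\Q)\backslash\GL_3(\A)$. A point $g$ determines the lattice $\Lambda_0(g)=\{v\in\Q^3:vg_{\rm fin}\in\widehat\Z^3\}$, with length $|vg_\infty|$. Put $\Lambda_i(g)=\Lambda_0(gd_i)$, where $d_1=\diag(1,1,q)$ and $d_2=\diag(1,q,q)$ at the finite places. Thus
\[
q\Lambda_2\subset\Lambda_0\subset\Lambda_1\subset\Lambda_2,
\]
with each index equal to $q$. Let $\mathcal Y$ be the quotient of $\mathcal X$ that parametrises pairs $\Lambda_1\subset\Lambda_2$ up to similarity. Given $\Lambda_1$, the lattice $\Lambda_2$ is uniformly distributed, and we write $\E$ for this average.

For a lattice $\Lambda$ scaled to covolume one, let $1/\alpha(\Lambda)$ be the length of a shortest nonzero vector in $\Lambda$ or its dual. We have the standard bounds
\begin{equation}\label{alpha}
\#\{v\in\Lambda:|v|\le Y\}\ll Y^3\alpha(\Lambda),\qquad\operatorname{vol}\{\alpha>Y\}\ll Y^{-3}\qquad(Y\ge1).
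\end{equation}

Let $H_1,H_2,H_3\in[1/P,P]$, and let $K=q^{c_0}$ with $c_0>0$ a small constant. Put $V_0(y)=yV'(y)-V(y)$ and
\[
h(z)=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}V_0(\Im\gamma z/H_1).
\]
This is a smooth compactly supported function of plane lattices up to similarity, and it has mean zero. For $l\in\Lambda_1$, let $X_l=h(\Lambda_2/\Z l)$ if $l$ is primitive in $\Lambda_2$, and $X_l=0$ otherwise. Scale $\Lambda_1$ to covolume one and define a function on $\mathcal Y$ by
\[
S=\sum_{l\in\Lambda_1/\pm1}V(|l|^3/K)X_l.
\]

\begin{lemma}\label{indep}
Suppose $\alpha(\Lambda_1)\le K^2$. Let $l_1,\dots,l_j\in\Lambda_1$, $j\le8$, be coplanar, pairwise non-proportional and of length $O(K^{1/3})$. For integers $1\le a_i\le7$,
\[
\E\big[X_{l_1}X_{l_2}^{a_2}\cdots X_{l_j}^{a_j}\big]\preceq K^Aq^{-\delta},
\]
with $A$ and $\delta$ independent of $c_0$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a plane that contains the $l_i$ and is spanned by lattice vectors of length at most $K^A$. Put $\Lambda'=\Lambda_1+(\Lambda_2\cap\mathfrak p)$ and $r=[\Lambda':\Lambda_1]$. A given divisor $r$ of $q$ occurs with probability at most $1/r$. It therefore suffices to prove the bound $(rK)^Aq^{-\delta}$ conditionally on $\Lambda'$. Each $l_i$ is primitive in $\Lambda_2$ exactly when it is primitive in $\Lambda'$, and we may assume that all of them are.

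Choose a basis $b_1,b_2,b_3$ of $\Lambda'$ with $b_1,b_2\in\mathfrak p$, and put $q'=q/r$. Then
\[
\Lambda_2=\Lambda'+\Z\,(x_1b_1+x_2b_2+b_3)/q',
\]
with $x$ uniform in $(\Z/q')^2$. Regarding $l_i$ as a vector in $\Z^2$, we have
\[
X_{l_i}=h\big((z_i+\det(l_i,x))/q'\big),
\]
where $z_i$ is independent of $x$ and $(\Im z_i)^{\pm1}\ll(rK)^A$.

Replace $x$ by $x+\sum_{i\ge2}n_il_i$ and average over $1\le n_i\le J$. The factor $X_{l_i}$ does not depend on $n_i$. Thus $j-1$ applications of Cauchy's inequality bound the $2^{j-1}$-th power of our expectation by $O^*(1)$ times the average, over $1\le n_i^0,n_i^1\le J$, of
\[
\frac1{q'}\sum_{\xi\bmod q'}\ \prod_{\omega\in\{0,1\}^{j-1}}h\Big(\frac{\xi+z_1+s_\omega}{q'}\Big),\qquad s_\omega=\sum_{i\ge2}\det(l_1,l_i)\,n_i^{\omega_i}.
\]
The points $n(\xi/q')t(q'^{-1/2})$ equidistribute in $\SL_2(\Z)\backslash\SL_2(\R)$, with an error $q'^{-\delta}$ times a Sobolev norm \cite[\S5]{ELS}. So this expression equals
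\[
\int\prod_\omega h\big(g(z_1+s_\omega)\big)\,dg+O^*\big((rKJ)^Aq^{-\delta}\big).
\]
Outside a proportion $O(J^{-1/2})$ of the choices, the $s_\omega$ are $J^{1/2}$ apart. Quantitative multiple mixing \cite[Theorem 1.1]{BEG} saves a power of the least mutual distance of the translations. As $h$ has mean zero, the integral is then $\preceq(rK)^AJ^{-\delta}$. Take for $J$ a small power of $q$.
\end{proof}

\begin{lemma}\label{short}
If $c_0$ is small enough, then $K^{-1/2}S=S_1+S_2$ on $\mathcal Y$, where
\[
\|S_1\|_2\preceq1,\qquad\|S_1\|_4^4\preceq K^{17/18},\qquad\|S_2\|_2\preceq K^{-1/6}.
\]
\end{lemma}

\begin{proof}
Write $\alpha=\alpha(\Lambda_1)$. The sum $S$ has $O(K\alpha)$ terms, so $S\preceq K\alpha$. Suppose $\alpha\le K^2$. By Lemma \ref{indep} the off-diagonal terms of $\E S^2$ contribute $O^*(1)$, and so $\E S^2\preceq K\alpha$.

The vectors $l$ lie on $O(K^{2/3}\alpha)$ affine lines parallel to a shortest vector of $\Lambda_1$, and the vectors on one line are coplanar. Expand the eighth power of the sum over a line carrying $n$ of them. By Lemma \ref{indep}, the monomials in which some $X_l$ occurs exactly once contribute $O^*(1)$ to the mean. There are $O(n^4)$ other monomials. The inequalities of Minkowski and Cauchy give
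\[
(\E S^8)^{1/8}\preceq\sum_{\rm lines}n^{1/2}\ll K^{5/6}\alpha.
\]
Therefore $\E S^4\le(\E S^2)^{2/3}(\E S^8)^{1/3}\preceq K^{26/9}\alpha^{10/3}$.

Let $S_1$ be the restriction of $K^{-1/2}S$ to $\alpha\le K^{1/6}$. By \eqref{alpha} we get $\|S_1\|_2\preceq1$ and $\|S_1\|_4^4\preceq K^{8/9+1/18}$. Finally,
\[
\|S_2\|_2^2\preceq\int_{\alpha>K^{1/6}}\alpha+K\int_{\alpha>K^2}\alpha^2\ll K^{-1/3}.\qedhere
\]
\end{proof}

\subsection{A long Hecke average}
For $(n,q)=1$, let $T_n$ be the Hecke operator given by $n^{-1}$ times the sum over superlattices of index $n$. Let $\mathcal D$ be the product of the following two fixed operators. The first is the Hecke operator at $2$ with eigenvalue $\prod_{i\ne j}(1-2\beta_i/\beta_j)$ at the Satake parameter $\beta$. The second is convolution with a smooth compactly supported bi-$\operatorname{O}(3)$-invariant probability density. Put
\[
\mathcal B=\frac{\mathcal D}{M}\sum_{(n,q)=1}V(n/M)T_n,\qquad M=H_2(q/K)^{1/2}.
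\]

\begin{lemma}\label{long}
The operator $\mathcal B$ has norm $\preceq1$ on $L^2(\mathcal Y)$ and norm $\preceq M^{1/2}$ on $L^4(\mathcal Y)$.
\end{lemma}

\begin{proof}
A non-generic representation in the spectrum of $\GL_3$ is either one-dimensional or induced from a character of $\GL_2\times\GL_1$. Two of its Satake parameters at $2$ have ratio $2$, so $\mathcal D$ kills it.

Any other representation $\sigma$ in the spectrum is an isobaric sum of unitary cuspidal representations. Each constituent $\sigma_i$ satisfies $L(1+\eps,\sigma_i\times\widetilde\sigma_i)\ll C(\sigma_i)^\eps$, where $C$ is the analytic conductor \cite{Li}. Hence $\sum_{n\le2M}|\lambda_\sigma(n)|\ll M^{1+\eps}C(\sigma)^\eps$. The smoothing in $\mathcal D$ absorbs the archimedean part of $C(\sigma)$, and the first claim follows. The norm on $L^\infty$ is trivially $\preceq M$. The Riesz--Thorin theorem gives the second claim.
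\end{proof}

Put $F_i=\mathcal BS_i$ and $F=F_1+F_2$. Lemmas \ref{short} and \ref{long} give
\begin{equation}\label{F}
\|F_1\|_2\preceq1,\qquad\|F_1\|_4^2\preceq q^{1/2}K^{-1/36},\qquad\|F_2\|_2\preceq K^{-1/6}.
\end{equation}
The function $S$ is an incomplete Eisenstein series for the Borel subgroup. Because of $\mathcal D$, the spectral expansion of $F$ involves only representations induced from unitary characters of the Borel subgroup. Thus $F$ is orthogonal to cusp forms and generates a tempered representation at each prime.

\subsection{Amplification}
Let $\omega$ be the central character of $\Pi$. We define $\Phi=\prod\Phi_v$ as follows. For $p\nmid N''$, let $\Phi_p=\one_{\Z_p^3}$. For $p^c\parallel N''$ with $c\ge1$, let $\Phi_p(v)$ be $\omega_p^{-1}(v_3)$ on $p^c\Z_p\times p^c\Z_p\times\Z_p^\times$, and zero elsewhere. Let $0\le\Phi_\infty\le1$ be a smooth bump near $e_3$. Put
\[
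E(g)=\frac1{2\pi i}\int_{(2)}\widetilde V(s-i\tau)H_3^sE(g,\Phi,s)\,ds.
\]
By Mellin inversion this is a weighted count of the vectors of normalised length at most $P^A$ in $\Lambda_0$. Hence $E\preceq\alpha(\Lambda_0)$.

\begin{lemma}\label{period}
If $\phi\in\Pi$ is tame, then $\int_{\mathcal X}\phi FE\preceq q^{-\delta}$.
\end{lemma}

\begin{proof}
Let $E_1$ be $E\cdot\one_{\alpha(\Lambda_0)\le Y}$ minus its mean, and put $T=F_1E_1$. Lemma \ref{cusp}, applied to $\phi$ and to $\phi({}^tg^{-1}w_0)$, gives $\int|\phi|^2\alpha(\Lambda_0)^3\preceq1$. Since $\int\phi F=0$, we get
\begin{equation}\label{trunc}
\int\phi FE=\int\phi T+O^*(Y^{-1/2}+YK^{-1/6}).
\end{equation}

We use Oh's bound \cite{Oh}. In a unitary representation of $\GL_3(\Q_p)$ without $\SL_3(\Q_p)$-fixed vectors, a spherical unit vector $v$ satisfies
\begin{equation}\label{oh}
|\langle\diag(p^a,p^b,p^c)v,v\rangle|\le(1+a-c)p^{-(a-c)/2},\qquad a\ge b\ge c.
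\end{equation}
By strong approximation, this applies to any function of mean zero on $\mathcal X$ that is fixed by a compact group with determinant $\widehat\Z^\times$.

Let $\gamma\in\GL_3(\A)$ be supported at one or two primes not dividing $qN''$. The function $B=(\gamma E_1)\overline{E_1}-\langle\gamma E_1,E_1\rangle$ is of the kind just described, and is spherical at each $p\mid q$. Let $B'$ be its average over the local stabilisers of $(\Lambda_1,\Lambda_2)$ at these primes. At $p$ this is an average over $p+1$ choices of $\Lambda_0$, any two of which are in relative position $\diag(p,1,p^{-1})$. So \eqref{oh} gives $\|B'\|_2^2\le4^{\omega(q)}q^{-1}\|B\|_2^2$. The function $(\gamma F_1)\overline{F_1}$ is invariant under the same stabilisers. Hence, by \eqref{F},
\[
\Big|\int(\gamma F_1)\overline{F_1}B\Big|\le\|F_1\|_4^2\|B'\|_2\preceq Y^2K^{-1/36},
\]
and therefore
\begin{equation}\label{split}
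\langle\gamma T,T\rangle=\langle\gamma F,F\rangle\langle\gamma E_1,E_1\rangle+O^*(Y^2K^{-1/36}).
\end{equation}

At an unramified prime we have $|\lambda_\Pi(\ell)^3-2\lambda_\Pi(\ell)\lambda_\Pi(\ell^2)+\lambda_\Pi(\ell^3)|=1$. So for some $j\le3$ and $|x_\ell|\le1$, the operator $\mathcal A=\sum_{\ell\sim L}x_\ell T_{\ell^j}$ satisfies
\[
\frac L{\log L}\Big|\int\phi T\Big|\ll\Big|\int\phi\,\mathcal AT\Big|\preceq\|\mathcal AT\|_2.
\]
The kernel of $T_{\ell_2^j}^*T_{\ell_1^j}$ is non-negative and has mass $O(L^6)$. Its integral against Harish-Chandra's function $\Xi$ is its Satake transform at the trivial parameter, which is $O(1)$. By temperedness, $\langle\gamma F,F\rangle\preceq\Xi(\gamma)$ \cite{CHH}.

Suppose $\ell_1\ne\ell_2$. Then \eqref{oh} gives $\langle\gamma E_1,E_1\rangle\preceq Y^2L^{-1/2}$ on the support of the kernel, except possibly on a central coset of mass $O(L^{-6})$. Summing \eqref{split} over all $\ell_1,\ell_2$, we find
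\[
\|\mathcal AT\|_2^2\preceq Y^2(L+L^{3/2}+L^8K^{-1/36}).
\]
Take $L=K^{1/300}$ and $Y=L^{1/8}$, and use \eqref{trunc}.
\end{proof}

\subsection{Unfolding}
\begin{proof}[Proof of Proposition \ref{adprop}]
Let $t_1+t_2+t_3=0$, and put
\[
z_j=s+t_j,\qquad\nu=\tfrac12(1+t_1-t_2),\qquad z^0=(0.9,\,0.8,\,0.7).
\]
Let $f_t^\circ(ua\kappa)=\prod|a_i|^{t_i+2-i}$ be the spherical section, and put
\[
f_t(g)=f_t^\circ(gd_2)\prod_{p\mid q}\one\big[\|e_3gd_1\|_p=\|e_3gd_2\|_p\big].
\]
The indicator says that the primitive vector of $\Lambda_2$ on the line $\Q e_3$ lies in $\Lambda_1$. Mellin inversion expresses $S$, up to an absolute constant, in terms of the Eisenstein series of $f_t$:
\begin{equation}\label{mellin}
\int\widetilde V\big(\tfrac{1-t_3}2\big)\widetilde V_0(-\nu)(qK)^{(1-t_3)/2}H_1^{-\nu}\operatorname{Eis}(f_t)\,dt.
\end{equation}
Let $\prod W'_v$ be the Whittaker function of $\operatorname{Eis}(f_t)$. Its Jacquet integrals converge absolutely in the region $\Re z_1>\Re z_2>\Re z_3>1/2$, in which we stay. We now choose $\phi$ and compute the local integrals.

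\emph{Primes $p\nmid q$.} Take for $W_p$ the newvector with $W_p(1)=1$. By the Casselman--Shalika formula and its analogue for newvectors (see \cite{Jo}),
\[
\Psi_p=v_p\prod_{i<j}(1-p^{-1-t_i+t_j})\prod_jL(z_j,\Pi_p).
\]
Here $v_p$ is the volume of the subgroup of $\GL_3(\Z_p)$ with last row $\equiv(0,0,*)\bmod N''$.

\emph{Primes $p\mid q$.} Take the Iwahori-fixed $W_p$ with $W_p(g_0)=p^{1/2}$; see \eqref{Wg}. We have $g_0d_2=\diag(p^{-1},1,1)w_0$ and $g_0d_1=\diag(p^{-1},p^{-1},1)w_0$, up to units. In the Jacquet integral of $f_t(w_0ug_0)$ write $u_{12}=x$, $u_{23}=y$ and $u_{13}=v/p$. This gives
\[
W'_p(g_0)=p^{t_3}\iiint_{|x|\le\max(1,|v|)}\frac{\psi_p(x+y)\,dx\,dy\,dv}{\max(1,|y|,|v-pxy|)^{1+t_1-t_2}\max(1,|v|)^{1+t_2-t_3}},
\]
where $\psi$ is the standard additive character. The part $|v|>1$ vanishes, as one sees by translating $x$ by $p^{-1}$. The rest equals $p^{t_3}(1-p^{-1-t_1+t_2})$. By Lemma \ref{local},
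\[
\Psi_p=\beta_p\,p^{3s-7/2+t_3}(1-p^{-1-t_1+t_2})\prod_jL(z_j,\Pi_p).
\]

\emph{The real place.} The Kirillov model of $\Pi_\infty$ contains every smooth $U_2$-equivariant function on $\GL_2(\R)$ with compact support modulo $U_2$ \cite{Ja}. By the closed graph theorem this inclusion is continuous. We may therefore take $W_\infty(\diag(g,1))=b(g)|\det g|^{-i\tau}$ with a fixed such function $b$, and $\phi$ is then tame.

For $v$ near $e_3$, let $g_v$ be the identity matrix with its last row replaced by $v$. Up to a constant,
\[
\Psi_\infty=\int\Phi_\infty(v)|v_3|^{s-1}\int_{U_2\backslash\GL_2(\R)}(W_\infty W'_\infty)\big(\diag(g,1)g_v\big)|\det g|^{s-1}dg\,dv.
\]
Estimating the Jacquet integral trivially gives $W'_\infty(a)\ll|a_1^{1+t_3}a_2^{t_2}a_3^{t_1-1}|$. Integration by parts adds rapid decay in $a_1/a_2$ and $a_2/a_3$, at the cost of a polynomial in $t$. The same holds for derivatives of $W'_\infty$. Thus $W'_\infty|\det|^{s-1}$ is square-integrable on $U_2\backslash\GL_2(\R)$ when $\Re z_3>1/2$.

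By Cauchy's inequality, the inner integral and its derivatives in $v$ are $\preceq(1+|t|)^A$. For suitable $b$, its value at $v=e_3$ is $\gg1$ in absolute value on a neighbourhood $\mathcal U$ of $z^0+i\tau(1,1,1)$ of fixed size. Taking $\Phi_\infty$ of radius $P^{-A}q^{-\eps}$, we obtain $1/\Psi_\infty\preceq1$ on $\mathcal U$.

\emph{Conclusion.} The operator $T_n$ acts on $\operatorname{Eis}(f_t)$ by $\sum_{abc=n}a^{-t_1}b^{-t_2}c^{-t_3}$. On $\Re z=z^0$, Mellin inversion shows that the eigenvalue of $\mathcal B$ is
\[
\widehat{\mathcal D}(t)M^{-t_3}\Big(\widetilde V(1-t_3)\zeta^{(q)}(1+t_1-t_3)\zeta^{(q)}(1+t_2-t_3)+O^*\big(M^{-1/20}(1+|t|)^A\big)\Big).
\]
The eigenvalue $\widehat{\mathcal D}(t)$ of $\mathcal D$ is nonzero at $z^0$. Insert \eqref{mellin} in the period, unfold, and move the contours to $\Re z=z^0$. The powers of $q$ and $K$ combine as
\[
K^{-1/2}(qK)^{(1-t_3)/2}M^{-t_3}q^{3s-7/2+t_3}=H_2^{-t_3}\prod_jq^{z_j-1}.
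\]
We arrive at
\begin{equation}\label{ft}
\int\phi FE=\int_{\Re z=z^0}\mathcal F(z)H_1^{-\nu}H_2^{-t_3}H_3^s\,dz+O^*(q^{-\delta}),\qquad\mathcal F(z)=\mathcal G(z)\prod_{j=1}^3\mathcal L(z_j).
\end{equation}
The function $\mathcal G$ does not depend on the $H_i$. It is holomorphic and $\preceq(1+|z|)^{-C}$, for any fixed $C$, on the tube $|\Re z-z^0|\le1/100$. After shrinking $\mathcal U$, we also have $1/\mathcal G\preceq1$ on $\mathcal U$.

Since $(\nu,t_3,s)$ are affine coordinates, \eqref{ft} computes the Fourier transform of $\mathcal F$ on $\Re z=z^0$. Let $H=\max H_i^{\pm1}$, now unrestricted. Lemma \ref{period}, with $PH$ in place of $P$, bounds this transform by $O^*(H^Aq^{-\delta})$. A shift within the tube and \eqref{conv} bound it by $O^*(H^{-\delta})$. Fourier inversion gives $\mathcal F\preceq q^{-\delta}$ on $\Re z=z^0$.

Hence $\prod\mathcal L(z_j)\preceq q^{-\delta}$ on a product of three vertical segments of fixed length, centred at the points $z_j^0+i\tau$. On one of these segments, $\mathcal L\preceq q^{-\delta/3}$ throughout. By \eqref{conv} and the two-constants theorem, $\mathcal L(1/2+i\tau)\preceq q^{-\delta}$ with a smaller $\delta$.
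\end{proof}

\section{Distribution of mass}\label{mass}

\subsection{Fourier coefficients of half-integral weight}
Let $T$ be a genuine function that is spherical outside $qR$, where $R\le P^A$ is even and prime to $q$. Suppose that
\begin{equation}\label{disp}
\langle T^m,T\rangle\preceq m^{-5/4}+m^Aq^{-\delta}\qquad\text{whenever }(m,qR)=1.
\end{equation}
Expanding the square and using \eqref{hecke}, we get for $j\in\{1,2\}$ and $|x_\ell|\le1$ that
\begin{equation}\label{amp}
\Big\|\sum_{\ell\sim L}x_\ell\mathcal T_{\ell^j}T\Big\|^2\preceq L^{3/2}+L^Aq^{-\delta}.
\end{equation}

\begin{lemma}\label{key}
Let $T$ satisfy \eqref{disp}. Assume that it is fixed by $n(\widehat\Z)$, by the Iwahori subgroups at $p\mid q$, and by the principal congruence subgroup of level $R$ away from $q$. Assume that its derivatives of each fixed order have $L^2$-norm $\preceq1$. If $D\in q^2\Z$ and $P^{-A}\le q^2Y\le P^A$, then
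\[
\int_0^1T\big(n(x)t(Y^{1/2})\big)e(Dx)\,dx\preceq q^{-1/2-\delta}.
\]
\end{lemma}

\begin{proof}
Translate on the left by $t(q)\in\SL_2(\Q)$. As $D/q^2$ is an integer, the integral becomes a Fourier coefficient of $\prod_{p\mid q}\mathsf U_pT$ at height $q^2Y$. So it suffices to bound this function on $\hgt\le P^A$. By \eqref{U},
\begin{equation}\label{Br}
\Big|\prod_{p\mid q}\mathsf U_pT\Big|\ll q^{-1/2+\eps}\sum_{r\mid q}\frac{|B_r|}r,\qquad B_r=\prod_{p\mid q/r}\mathsf P_p\prod_{p\mid q}\mathsf M_p\,T.
\end{equation}
The map $T\mapsto B_r$ is a contraction, and it commutes with differentiation and with the $\mathcal T_m$. The function $B_r$ is fixed by a subgroup of index $\preceq r$. Sobolev's inequality therefore gives $B_r\preceq r^{1/2}$ on $\hgt\le P^A$.

For small $r$ we decompose $B_r$ spectrally. The part with weight or Casimir eigenvalue exceeding $Q$ in absolute value has norm $\preceq1/Q$. By the upper bound in Weyl's law, the rest is a sum of $O^*((rQ)^A)$ orthogonal pieces. Each piece is either a Hecke eigenfunction, or an integral of Eisenstein series with a fixed character over an interval of length $(\log L)^{-2}$.

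By \eqref{hecke}, one of the eigenvalues of $\mathcal T_\ell$ and $\mathcal T_{\ell^2}$ always has absolute value at least $1/2$. So on each piece some operator as in \eqref{amp} is $\gg L/\log L$. Therefore
\[
\|B_r\|^2\preceq Q^{-2}+(rQ)^A(L^{-1/2}+L^Aq^{-\delta}).
\]
Take for $L$ a small power of $q$, and for $Q$ a small power of $L$. This gives $\|B_r\|\preceq r^Aq^{-\delta}$. Interpolation with higher derivatives gives a bound of the same shape for each fixed Sobolev norm, and hence pointwise on $\hgt\le P^A$. Thus $B_r\preceq\min(r^{1/2},r^Aq^{-\delta})$, and \eqref{Br} proves the lemma.
\end{proof}

\begin{lemma}\label{thetalem}
Let $\varphi\in\pi$ be tame. Let $\Theta$ be the unary theta function of a Schwartz function $\phi$ on $\A$. Suppose that $\phi$ has level at most $P^A$ and prime to $q$, and that its Schwartz seminorms are $\preceq1$. Then $T=\varphi\overline\Theta$ satisfies \eqref{disp}, and its derivatives of each fixed order have $L^2$-norm $\preceq1$.
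\end{lemma}

\begin{proof}
Consider two such pairs $(\varphi_i,\Theta_i)$. As in \cite{N4}, Poisson summation in one variable gives
\[
\overline{\Theta_1}\Theta_2(g)=\sum_{v\in\Q^2}\Phi(vg),\qquad g\in\SL_2(\A).
\]
Here $\Phi$ is a partial Fourier transform of $\overline{\phi_1}\otimes\phi_2$. It is $\one_{\Z_p^2}$ at $p\mid q$, and the numbers $\Phi(0)$ and $\widehat\Phi(0)$ are $\int_\A\overline{\phi_1}(x)\phi_2(\pm x)dx$.

Integrate against $\varphi_1\overline{\varphi_2}$. The term $v=0$ gives $\Phi(0)\langle\varphi_1,\varphi_2\rangle$. Unfolding the other terms and applying Mellin inversion on $\Q^\times\backslash\A^\times$ gives a constant times
\[
\sum_\chi\int_{(2)}\prod_v\Psi_v\big(s,W_{1,v}\cdot\chi_v\circ\det,\overline{W_{2,v}},\Phi_v\big)\,ds.
\]
Only characters of conductor at most $P^A$ and prime to $q$ contribute. Move to $\Re s=1/2$. The only pole occurs for $\chi=1$ at $s=1$, and gives a constant times $\widehat\Phi(0)\langle\varphi_1,\varphi_2\rangle$.

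On the new line, the places dividing $R\infty$ contribute $O^*((1+|s|)^{-C})$ for any fixed $C$. This follows from the standard bounds for tempered Whittaker functions \cite[\S3.2]{MV} and integration by parts. By Lemma \ref{local} and Proposition \ref{adprop}, the other places contribute
\[
\preceq q^{-1/2}|L(s,\chi)L(s,\Ad\pi\otimes\chi)|\preceq q^{-\delta}(1+|s|)^A.
\]
We conclude that
\[
\langle\varphi_1\overline{\Theta_1},\varphi_2\overline{\Theta_2}\rangle\preceq\big(|\Phi(0)|+|\widehat\Phi(0)|\big)|\langle\varphi_1,\varphi_2\rangle|+q^{-\delta}.
\]
Applied to derivatives of $\varphi$ and $\Theta$, this gives the bounds for the norms. Now apply it to $(\varphi^m,\Theta^m)$ and $(\varphi,\Theta)$, with $Pm$ in place of $P$. Then $\Phi(0),\widehat\Phi(0)\preceq m^{-1/2}$, and $\langle\varphi^m,\varphi\rangle\preceq m^{-1+\eps}$ by temperedness. This gives \eqref{disp}.
\end{proof}

\subsection{Equidistribution}
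\begin{prop}\label{que}
Let $m\le P$ be prime to $2N$, and put $\mu(z)=\ff(z)\overline{\ff(m^2z)}$. Let $F$ be a bounded $\Gamma_0(4m^2)$-invariant function supported on $\hgt\le P$. Then
\[
\int\mu F=\int\mu\int F+O^*(q^{-\delta}\|F\|_\infty).
\]
\end{prop}

\begin{proof}
The Fourier coefficients of $\mu$ are
\[
\mu_H(y)=(my)^k\sum_{n_1-m^2n_2=H}a(n_1)a(n_2)e^{-2\pi(n_1+m^2n_2)y}.
\]
The function $\mu$ is invariant under the Atkin--Lehner involutions at $p\mid q$. Its average over $\Gamma_0(4Nm^2)\backslash\Gamma_0(4N'm^2)$ is therefore
\[
\frac1{\sigma(q)}\sum_{r\mid q}\sum_{j\bmod r}\mu\Big(\frac{z+j}r\Big)=\frac1{\sigma(q)}\sum_{r\mid q}r\sum_{h\in\Z}\mu_{hr}(y/r)e(hx),\qquad\sigma(q)=\sum_{r\mid q}r.
\]
It suffices to show that this is $\int\mu+O^*(q^{-\delta})$ for $P^{-A}\le y\le P$.

Deligne's bound gives $\mu_{hr}(y/r)\preceq e^{-|h|y}$. So we need only consider the terms in which $q/r$ is at most a small power of $q$ and $|h|\le P^A\log^2q$. For such a term we replace $q$ by $r$, and we absorb $q/r$, $h$ and $\log q$ into $P$. It remains to prove that
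\begin{equation}\label{goal}
\mu_{hq}(y)=\one_{h=0}\int\mu+O^*(q^{-\delta}),\qquad|h|\le P,\quad P^{-A}\le qy\le P^A.
\end{equation}

Let $h=0$. The series $\sum\lambda(m^2n)\lambda(n)n^{-s}$ equals $\zeta(s)L(s,\Ad\pi)/\zeta(2s)$ times a finite Euler product, which is $\preceq1$ on $\Re s\ge1/2$. Mellin inversion and Proposition \ref{adprop} show that $\mu_0(y)$ is a constant plus $O^*(y^{1/2}q^{1/2-\delta})$. The constant is $\lim_{y\to0}\mu_0(y)=\int\mu$.

Let $h\ne0$. We use the Hecke relation
\[
a(n_1)a(n_2)=\sum_{c\mid(n_1,n_2),\ (c,N)=1}c^{k-1}a(n_1n_2/c^2),
\]
in which necessarily $c\mid h$. Put $u=(n_1+m^2n_2)/c$ and $H=hq/c$, and rename $cy$ as $y$. Then \eqref{goal} reduces to
\begin{equation}\label{quad}
y^k\sum_{\substack{u>|H|\\u\equiv H\ (2m^2)}}a\Big(\frac{u^2-H^2}{4m^2}\Big)e^{-2\pi uy}\preceq q^{-\delta},\qquad0\neq H\in q\Z.
\end{equation}
Put $Y^{1/2}=y/\log^2q$. The terms with $uY^{1/2}>1/2$ are negligible, so we may assume $|H|Y^{1/2}\le1/2$. Choose a smooth function $b$ supported in $(0,2)$, equal to $1$ on $[|H|Y^{1/2},1]$, with derivatives $\preceq1$. Let $\phi_\infty(v)=b(v)\exp(2\pi v^2-2\pi v\log^2q)$, and let $\phi_{\rm fin}$ be the indicator of $H+2m^2\widehat\Z$. The associated theta function satisfies
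\[
\Theta\big(n(x)t(Y^{1/2})\big)=Y^{1/4}\sum_{u\equiv H\ (2m^2)}\phi_\infty(uY^{1/2})e(u^2x).
\]
Let $T=\ff(4m^2\,\cdot)\overline\Theta$ and $D=H^2$. Up to a negligible error, the integral in Lemma \ref{key} is the left side of \eqref{quad} multiplied by
\[
(2m/\log^2q)^ke^{2\pi H^2Y}Y^{1/4}.
\]
Since $Y^{-1/4}\preceq q^{1/2}$, Lemmas \ref{key} and \ref{thetalem} prove \eqref{quad}.
\end{proof}

\section{The double Dirichlet series}\label{mds}

For odd $d>0$ let $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\bmod4$. Put
\[
g_d(n)=\frac1{\epsilon_d\sqrt d}\sum_{a\bmod d}\Big(\frac ad\Big)e\Big(\frac{an}d\Big),\qquad D_d(s)=\sum_{n\ge1}\frac{\lambda(n)g_d(n)}{n^s}.
\]
Let $d_0$ be the squarefree part of $d$, and let $d^*=(-1)^{(d-1)/2}d_0$. This is a fundamental discriminant. For $(n',d)=1$ we have $g_d(nn')=\chi_{d^*}(n')g_d(n)$, so
\[
D_d(s)=L^{(d)}(s,\pi\otimes\chi_{d^*})\sum_{n\mid d^\infty}\lambda(n)g_d(n)n^{-s}.
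\]
The last sum converges for $\Re s>0$. Hence
\begin{equation}\label{imp}
D_d(1/2)\ne0\quad\Longrightarrow\quad L(1/2,\pi\otimes\chi_{d^*})\ne0.
\end{equation}
Define
\[
Z_\pm(w)=\sum_{d\text{ odd}}\Big(\frac{\pm1}d\Big)\frac{D_d(1/2)}{d^w}.
\]

\begin{prop}\label{Zprop}
The series $Z_\pm(w)$ continue meromorphically to $\Re w>1/2$, with polynomial growth in vertical strips. The only pole is a simple pole of $Z_+$ at $w=1$, whose residue $\rho_f$ satisfies $|\rho_f|\gg N^{-\eps}$. On $\Re w=1/2+2\eps$,
\[
Z_\pm(w)\preceq q^{1/2-\delta}(1+|w|)^A.
\]
\end{prop}

\subsection{Continuation and residue}
Let $\vartheta(z)=y^{1/4}\sum_{n\in\Z}e(n^2z)$. The Eisenstein series of $\Gamma_0(4)$ at the cusp $0$ that transform like $\overline\vartheta$ and $\vartheta$ are, respectively,
\[
E_\pm(z,u)=\sum_{d\text{ odd}}\sum_{a\in\Z}\epsilon_d^{\mp1}\Big(\frac ad\Big)\frac{y^u}{|dz-a|^{2u}}\exp\Big(\pm\frac i2\arg\frac{dz-a}i\Big).
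\]
In $\Re u>1/2$ their only pole is a simple one at $u=3/4$. The residues are nonzero multiples of $\overline\vartheta$ and $\vartheta$; see \cite{GH}. For $\Re u,\Re v>1$ put
\[
I_\pm(u,v)=\int_0^\infty\!\!\int_0^1\ff(z)E_\pm(z,u)y^{v-2}\,dx\,dy.
\]
This converges absolutely, since $\ff$ is cuspidal. A beta integral shows that a single $d$ contributes
\[
\frac{(2\pi)^{2u}\,\Gamma(\frac k2+u+v-1)\Gamma(\frac k2+v-u)}{(4\pi)^{k/2+u+v-1}\,\Gamma(u\pm\frac14)\Gamma(\frac k2+v\mp\frac14)}\Big(\frac{\pm1}d\Big)\frac{D_d(\frac12+v-u)}{d^{2u-1/2}},
\]
first for large $\Re v$ and then by continuation. For $v=u$ the gamma factor has no zeros or poles in $\Re u>1/2$, and its reciprocal grows polynomially in vertical strips. We may therefore study $I_\pm(u,u)$ in place of $Z_\pm(2u-1/2)$.

Let $G_v$ be the Eisenstein series of $\Gamma_0(4N)$ at $\infty$, with parameter $\bar v$ and the multiplier of $\ff E_\pm$. Its weight is $k'=k\mp1/2$. Folding gives
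\begin{equation}\label{fold}
I_\pm(u,v)=\operatorname{vol}(\Gamma_0(4N)\backslash\mathbb H)\,\langle\ff E_\pm(\cdot,u),G_v\rangle,
\end{equation}
and this provides the continuation. The poles of $\overline{G_v}$ in $\Re v>1/2$ are those of its diagonal scattering coefficient. Up to a constant this coefficient is
\begin{equation}\label{scat}
\frac{4^{-v}\Gamma(2v-1)}{\Gamma(v+k'/2)\Gamma(v-k'/2)}\sum_{4N\mid c,\ c=\square}\frac{\varphi(c)}{c^{2v}},
\end{equation}
where $\varphi$ is Euler's function. So the only possible pole is at $v=3/4$. Polynomial growth follows from \eqref{scat} and the Maass--Selberg relation.

For the sign $+$, the factor $1/\Gamma(v-k'/2)$ removes this pole. The residue of $I_+$ at $u=3/4$ is a nonzero absolute constant times
\[
(4\pi)^{3/4-k/2-v}\,\Gamma(k/2+v-3/4)\sum_{n\ge1}\lambda(n^2)n^{1/2-2v}.
\]
At $v=3/4$ the continuation of the Dirichlet series equals $L(1,\Ad\pi)N^{o(1)}$. This is $\gg N^{-\eps}$ by \cite{HL}.

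For the sign $-$, the residue at $u=3/4$ vanishes, because $\ff\vartheta$ has no constant term. The residue of $G_v$ at $v=3/4$ is obtained by raising a holomorphic form of weight $1/2$ on $\Gamma_0(4N)$ with trivial character. By Serre and Stark \cite{SS}, such forms are spanned by series $\sum\chi(n)e(tn^2z)$, where $\chi$ is the character of $\Q(\sqrt t)$ and $t\operatorname{cond}(\chi)^2\mid N$. These series have level prime to $q$. Since $f$ is new at $q>1$, this residue also contributes nothing to \eqref{fold}.

\subsection{The bound}
Let $\Re u=1/2+\eps$ and $|u|\le P$. Write $E=E_\pm(\cdot,u)$ and $G=G_u$. By \eqref{fold} it remains to show that
\begin{equation}\label{target}
\langle\ff E,G\rangle\preceq q^{-1/2-\delta}.
\end{equation}
The Maass--Selberg relation and \eqref{scat} give
\begin{equation}\label{ms}
\|G\cdot\one_{\hgt\le Y}\|\preceq q^{-1/2}Y^{2\eps},\qquad Y\ge1.
\end{equation}
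The eigenvalue $\lambda_G(\ell)$ of $\mathcal T_\ell$ on $G$ has absolute value at least $\ell^{2\eps}-\ell^{-2\eps}$. This is at least $2$ for all the primes used below. We split the integral in \eqref{target} at $\hgt=Y$, where $Y$ is a small power of $q$.

\subsubsection{The bulk}
Put $B=E\cdot\one_{\hgt\le Y}$ and $T=\ff B$. For $(m,2N)=1$ we have
\[
|\langle T^m,T\rangle|=\Big|\int\mu F\Big|,\qquad F(z)=B(z)\overline{B(m^2z)}.
\]
Here $\int\mu\preceq m^{-1+\eps}$ by temperedness, and $\int F\preceq Y^2m^{-1/2}$ by \eqref{decay}. So Proposition \ref{que} shows that $T$ satisfies \eqref{disp}, with $PY$ in place of $P$.

Choose the $x_\ell$ so that $\mathcal A=\sum_{\ell\sim L}x_\ell\mathcal T_\ell$ has eigenvalue $\gg L/\log L$ on $G$. The function $\mathcal AT$ is supported on $\hgt\le4L^2Y$. By \eqref{amp} and \eqref{ms},
\begin{equation}\label{bulk}
\langle T,G\rangle\preceq L^{-1}|\langle\mathcal AT,G\rangle|\preceq q^{-1/2}Y^A(L^{-1/4}+L^Aq^{-\delta}).
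\end{equation}

\subsubsection{The cusps}
On $\hgt>1$ we use the coordinates $n(x)t(y^{1/2})\kappa$, with $x\in\Q\backslash\A$, $y>1$ and $\kappa$ in the maximal compact subgroup. The constant term of $E$ is $\preceq y^{1/2+\eps}$, and the rest of $E$ is $\preceq1$. By Lemma \ref{cusp} and \eqref{ms}, the latter contributes $O^*(q^{-1/2}Y^{-1/4})$ on $y>Y$.

For the constant term we apply Parseval's identity in $x$. It pairs the Fourier coefficients $\ff_\xi$ and $G_\xi$ with $0<\xi\in(4N)^{-1}\Z$. Since $\ff_\xi$ is proportional to $y^{k/2}e^{-2\pi\xi y}$, the terms with $\xi>1$ are negligible. For the others we use the Hecke relations, in the spirit of Soundararajan \cite{So}. Put
\[
\mathcal M(\xi,Y_1)=\int_{Y_1}^{2Y_1}\!\!\int|G_\xi(t(y^{1/2})\kappa)|^2\,d\kappa\,\frac{dy}{y^2}.
\]
Let $\ell\nmid2N$, and let $\xi$ be an $\ell$-adic unit. We have $G_{\ell^2\xi}(g)=G_\xi(t(\ell)g)$, and $t(\ell)$ lies in the maximal compact subgroup at all finite places other than $\ell$. Shimura's formula for the action of $\mathcal T_\ell$ on Fourier coefficients \cite{Sh} therefore gives
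\[
\mathcal M(\ell^2\xi,Y_1/\ell^2)=|\lambda_G(\ell)\pm\ell^{-1/2}|^2\mathcal M(\xi,Y_1)\ge\mathcal M(\xi,Y_1).
\]
Let $Y_1\ge Y$, and sum over $0<\xi\le1$ and $\ell\sim Y_1^{1/2}/2$. Each $\xi$ excludes $O(\log N)$ primes, and each value of $\ell^2\xi$ arises $O(\log NY_1)$ times. The left side involves only heights in $[1,8]$. So \eqref{ms} gives
\[
\sum_{0<\xi\le1}\mathcal M(\xi,Y_1)\preceq q^{-1}Y_1^{-1/2+\eps}.
\]
By Cauchy's inequality and Lemma \ref{cusp}, the range $Y_1<y\le2Y_1$ contributes $O^*(q^{-1/2}Y_1^{-1/4+\eps})$. Summing dyadically, the whole region $\hgt>Y$ contributes $O^*(q^{-1/2}Y^{-1/4})$.

In \eqref{bulk} take for $L$ a small power of $q$, and for $Y$ a small power of $L$. This proves \eqref{target}, and with it Proposition \ref{Zprop}. \qed

\section{Levels with a large square factor}\label{theta}

In this section $N$ is arbitrary, and $M=16(NN_0)^{1/2}=16\prod_{p^c\parallel N}p^{\lceil c/2\rceil}$.

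Since $\eta$ is permissible, some fundamental discriminant of sign $\eta$ and prime to $2N$ gives a twist with root number $+1$. By \cite[Theorem B]{FH}, there is then a fundamental discriminant $D$ with the same local characters at the places dividing $2N\infty$ and with $L(1/2,\pi\otimes\chi_D)\ne0$. The size of $D$ will play no role.

\begin{lemma}\label{vv}
There is an irreducible unitary representation $\rho$ of $\operatorname{Mp}_2(\Z)$, of level dividing $4M$, and a vector-valued cusp form of type $\rho$,
\[
G(z)=y^{(k+1)/4}\sum_{\xi\in\frac14\Z,\ \eta\xi>0}c(\xi)e(\xi x/M)e^{-2\pi|\xi|y/M},
\]
with the following properties. If $c(\xi)\ne0$, then $L(1/2,\pi\otimes\chi_\xi)\ne0$, where $\chi_\xi$ is the character of $\Q(\sqrt\xi)$. Moreover $c(\xi)\neq0$ for some $\xi\equiv D\bmod M$.
\end{lemma}

\begin{proof}
Equip the traceless $2\times2$ matrices with the form $Q=-\det$. Let $\widetilde\pi$ be the theta lift of $\pi\otimes\chi_D$ with respect to $\psi(Dx/M)$. We use the following results of Waldspurger \cite{W1,W2}.
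\begin{itemize}
\item The lift is cuspidal, and is nonzero because $L(1/2,\pi\otimes\chi_D)\ne0$. It is the product of the local lifts.
\item Its Fourier coefficients of index $\xi/M$ vanish unless $L(1/2,\pi\otimes\chi_\xi)\ne0$.
\item It is spherical at every $p\nmid2N$. This includes $p\mid D$, where the twists of $\pi_p$ and $\psi_p$ cancel.
\item At infinity it is the discrete series of extreme weight $\eta(k+1)/2$.
\end{itemize}

Let $p\mid2N$ and $p^c\parallel N$. A diagonal translate $v$ of the newvector of $\pi_p\otimes\chi_D$ is fixed by the principal congruence subgroup of level $p^{\lceil c/2\rceil}$. Let $\mathcal H$ be the local Hecke integral at $1/2$. It is invariant under the diagonal torus $\mathbf T$, and $\mathcal H(v)\ne0$.

Let $x_0=\diag(1,-1)$, let $\Lambda$ be the lattice of integral traceless matrices, and let $\phi_p$ be the indicator of $x_0+M\Lambda_p$. The Whittaker functional of the local lift of $\phi_p\otimes v$ is
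\[
\int_{\mathbf T\backslash\operatorname{PGL}_2(\Q_p)}\phi_p(g^{-1}x_0g)\mathcal H(gv)\,dg.
\]
If $x=g^{-1}x_0g\equiv x_0\bmod M$, then $\kappa=(1+x_0x)/2$ satisfies $x_0\kappa=\kappa x$ and $\kappa\equiv1\bmod M/2$. So $g\in\mathbf T\kappa$ and $\kappa v=v$. Hence the integral is a positive multiple of $\mathcal H(v)$, and the local lift is nonzero.

Take these vectors at $p\mid2N$, spherical vectors at the other primes, and the extreme weight vector at infinity. The $\phi_p$ lie in the finite Weil representation of the even lattice $(M\Lambda,DQ/M)$, whose level at these primes is $4M$. On their support $Q\equiv1\bmod M$. So the resulting nonzero form generates a representation of $\operatorname{Mp}_2(\Z)$ of level dividing $4M$, and its own frequencies are $\xi/M$ with $\xi\equiv D\bmod M$. Choose an irreducible summand in which this form has a nonzero component. An orthonormal basis of the summand gives the entries of $G$.
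\end{proof}

Let $e_2$ be the projection onto the $i$-eigenspace of $\rho(n(M/4))$. For odd $p\mid N$, let $e_p$ be the projection onto the fixed space of $\rho(n(4M/p))$. Put
\[
\mathsf e=e_2\prod_{p\mid N,\ p>2}(1-e_p).
\]
Then $\mathsf ec(\xi)=c(\xi)$ if $\xi$ is an integer with $\xi\equiv1\bmod4$ and $(\xi,N)=1$. Otherwise $\mathsf ec(\xi)=0$. By Lemma \ref{vv}, $\mathsf e\neq0$.

\begin{lemma}\label{sieve}
Put $J=2\cdot9^{\omega(N)}$. For every vector $v$ there is $\gamma\in\operatorname{Mp}_2(\Z)$, with entries $O(J)$, such that $\|v\|^2\ll3^{\omega(N)}\|\mathsf e\rho(\gamma)v\|^2$.
\end{lemma}

\begin{proof}
We have $\rho=\bigotimes\rho_p$ with each $\rho_p$ irreducible, and $e_p$ acts on the factor $\rho_p$. The projection $e_2$ commutes with all $\gamma\equiv1\bmod64$. So it has boundedly many conjugates, and by Schur's lemma their sum is a scalar $\ge1$. After replacing $v$ by $\rho(\gamma_0)v$ for a bounded $\gamma_0$, we may assume that $\|e_2v\|\gg\|v\|$.

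Let $p$ be odd and $p^j\parallel M$. The conjugates of $e_p$ are indexed by $\mathbb P^1(\mathbb F_p)$, and their sum is again a scalar. We claim that this scalar is at most $2$. If $j=1$, it is $p+1$ times the proportion of unipotent-fixed vectors in a nontrivial irreducible representation of $\SL_2(\mathbb F_p)$. That proportion is $0$, $1/p$ or $2/(p+1)$. If $j\ge2$, the kernel of reduction modulo $p^{j-1}$ is $\mathfrak{sl}_2(\mathbb F_p)$. It acts through nontrivial characters, because $e_p\ne1$. Each such character is trivial on at most two nilpotent lines, which proves the claim.

Put $\gamma_t=\left(\begin{smallmatrix}1&0\\64t&1\end{smallmatrix}\right)$ and $e_p(t)=\rho(\gamma_t)^{-1}e_p\rho(\gamma_t)$. This depends only on $t\bmod p$, and its mean $\bar e_p$ satisfies $0\le\bar e_p\le2/p$. The sum of the non-negative operators $\prod_{p\mid r}e_p(t)$ over a period has norm at most $2^{\omega(r)}$. Inclusion--exclusion now gives the operator inequality
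\[
\frac1J\sum_{t=1}^J\prod_{p>2}(1-e_p(t))\ge\prod_{p>2}(1-\bar e_p)-\frac{3^{\omega(N)}}J\ge\frac12\cdot3^{-\omega(N)}.
\]
Evaluate the associated quadratic forms at $e_2v$, and take the best $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
The function $\|G\|$ is bounded and $\SL_2(\Z)$-invariant. Normalise its supremum to be $1$. Then $\|c(\xi)\|\ll(|\xi|/M)^{(k+1)/4}$.

Let $C$ be a large constant, and suppose that $\mathsf ec(\xi)=0$ for all $|\xi|\le CMJ^2\log2N$. If $\Im z=1/2$ and $\gamma$ has entries $O(J)$, then $\Im\gamma z\gg J^{-2}$. The Fourier expansion gives
\[
\|\mathsf e\rho(\gamma)G(z)\|=\|\mathsf eG(\gamma z)\|\ll(2N)^{A-\delta C}.
\]
By Lemma \ref{sieve}, $\|G\|$ satisfies a bound of the same shape on the line $y=1/2$. Hence $\|c(\xi)\|\ll(2N)^{A-\delta C}e^{\pi|\xi|/M}$ for all $\xi$. Summing the Fourier expansion, we get $\|G\|\ll(2N)^{A-\delta C}$ for all $y\ge\sqrt3/2$. For large $C$ this contradicts the normalisation.

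So $c(\xi)\ne0$ for some integer $\xi\equiv1\bmod4$ with $(\xi,N)=1$ and $0<\eta\xi\ll MJ^2\log2N$. Take for $d$ the discriminant of $\Q(\sqrt\xi)$, which divides $\xi$.
\end{proof}

\section{Endgame}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q$ be the product of the odd primes that divide $N$ exactly once, and put $N'=N/q$. Let $c>0$ be small in terms of $k$.

Suppose first that $N'\ge N^c$. The odd part of $N'$ is squarefull, so
\[
(NN_0)^{1/2}\le2qN'^{2/3}\le2N^{1-c/3}.
\]
In this case Theorem \ref{second} gives the result.

Suppose now that $N'<N^c$, so that $q>1$. Apply Mellin inversion to $\frac12(Z_++\eta Z_-)$ and move the contour to $\Re w=1/2+2\eps$. Proposition \ref{Zprop}, with $P=2N'$, gives constants $A,\delta_0>0$ depending only on $k$ such that
\begin{equation}\label{moment}
\sum_{d\equiv\eta\ (4)}D_d(1/2)V\Big(\frac dX\Big)=\frac12\rho_f\widetilde V(1)X+O\big(N'^AN^{1/2-\delta_0}X^{1/2+2\eps}\big).
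\end{equation}
Choose $c\le\delta_0/(4A)$ and $X=N^{1-\delta_0}$. The error term is then $O(XN^{-\delta_0/4+2\eps})$, while $|\rho_f|\gg N^{-\eps}$. So for large $N$ the sum is nonzero. By \eqref{imp}, some odd fundamental discriminant $d^*$ with $0<\eta d^*\le2X$ satisfies \eqref{nv}. Bounded $N$ is covered by Theorem \ref{second}.
\end{proof}

\end{document}
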